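\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Gr}{\mathrm{Gr}}

\begin{document}

\title{Spectral curves and the classification of multi-field integrable equations on quad-graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

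\begin{abstract}
Three-dimensionally consistent systems on quad-graphs with any number of fields are classified up to B\"acklund transformations and solvable extensions. The systems are assumed to be birational and to degenerate in the usual way when two lattice parameters coincide. No Lax pair, tetrahedron property or special form of the equations is assumed. The invariants are an algebraic curve, a simple Lie algebra over it, and dominant coweights. All their values occur, including curves of every genus. Quadrirational Yang-Baxter maps occur only in genus zero and one, which gives an obstruction to deriving such maps from symmetries.
\end{abstract}

\section{Introduction}

The Yang-Baxter (YB) relation for maps \cite{Dr,V} and the three-dimensional consistency of equations on quad-graphs \cite{N,BS} are two forms of one compatibility condition on a cube. For a single field the basic classification results are due to Adler, Bobenko and Suris \cite{ABS2,ABS1}. Much less is known for several fields. Papageorgiou, Tongas and Veselov \cite{PTV}, who obtained YB maps from symmetries of consistent equations, noted that multi-field equations lacked a classification. They also asked how far their symmetry method extends, and in which lattice dimension it works. Lists of equations of a prescribed form have been found since \cite{Hi}. But even for the Boussinesq family, the recent paper \cite{SZN} reports that no structure is known which organises the equations and the relations between them.

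In this paper we give a classification for any number of fields. The idea can be seen on the discrete potential KdV equation $(f_{1,2}-f)(f_1-f_2)=\alpha-\lambda$. Solving it for $z=f_2$ in terms of $y=f_{1,2}$ gives
\begin{equation}\label{kdv}
z=f_1+\frac{\lambda-\alpha}{y-f}.
\end{equation}
At $\lambda=\alpha$ this map collapses to the point $f_1$. We call this property \emph{regularity}. For a YB map it follows from the familiar condition that $R(\alpha,\alpha)$ is the permutation. The derivatives of (\ref{kdv}) in $\alpha$ and $f$ are the vector fields
\[
-\frac{z-f_1}{\lambda-\alpha}\,\partial_z,\qquad \frac{(z-f_1)^2}{\lambda-\alpha}\,\partial_z .
\]
As $f_1$ and $\alpha$ vary they span $\mathfrak{sl}_2$ over the field of rational functions of $\lambda\in\PP^1$. The singularity of (\ref{kdv}) at $\lambda=\alpha$ is that of $\mathrm{diag}(\lambda-\alpha,1)$, which is the fundamental coweight $\omega$. So the equation determines a triple $(\PP^1,\mathfrak{sl}_2,\omega)$. We show that consistency and regularity always produce data of this kind.

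Let $A$ be the curve of lattice parameters. \emph{Spectral data} $\fD=(C,\fs,B,\mu)$ over $A$ consist of
\begin{itemize}
\item a smooth projective curve $C$, not necessarily connected;
\item an absolutely simple Lie algebra $\fs$ over the function field of each component of $C$;
\item a curve $B\subset A\times C$ which dominates $C$, and on whose components both projections are non-constant;
\item a locally constant choice $\mu$ of a non-zero dominant coweight of the fibre of $\fs$ at the generic points of $B$.
\end{itemize}
Thus a generic $\alpha\in A$ determines a finite set $D(\alpha)\subset C$ labelled by coweights $\mu_p$. We put $d(\fD)=\sum_{p\in D(\alpha)}\langle2\rho,\mu_p\rangle$, where $2\rho$ is the sum of the positive roots. In the simplest case $A=C$, $B$ is the diagonal and $\fs$ is constant, so that $\fD$ is a triple $(C,\fs,\mu)$ as above.

The systems and transformations in the next theorem are defined in section \ref{sec:def}. They include regular quadrirational YB maps and multi-field quad equations, with or without additional relations on the edges.

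\begin{thm}\label{main}
To every regular consistent system $\cS$ with $d$ degrees of freedom on an edge one can assign spectral data $\fD(\cS)$, possibly empty, with $d(\fD(\cS))\le d$ and with the following properties.
\begin{enumerate}
\item[(i)] Invertible B\"acklund transformations preserve $\fD(\cS)$ up to isomorphism.
\item[(ii)] All non-empty spectral data $\fD$ occur. They belong to a system $\cH(\fD)$ with $d=d(\fD)$ whose fields sit on the vertices.
\item[(iii)] If $\fD=\fD(\cS)$ is non-empty, there is a B\"acklund transformation from $\cS$ to $\cH(\fD)$. It is invertible if $d=d(\fD)$. In general its fibres on the edges lie in the orbits of a solvable Lie algebra of vector fields. If $\fD$ is empty, a solvable Lie algebra acts transitively on the edge variables.
\end{enumerate}
\end{thm}

Call $\cS$ \emph{semisimple} if $d=d(\fD(\cS))$. The theorem says that \emph{the B\"acklund classes of semisimple systems are in bijection with the isomorphism classes of non-empty spectral data}, and that every other system is a solvable extension of a semisimple one or is solvable itself. The second theorem locates the YB maps in this classification.

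\begin{thm}\label{yb}
(i) If a regular consistent system has $v$ degrees of freedom on a vertex, then each component of $C$ has genus $g$ with $(g-1)\dim\fs\le v$. In particular $g\le1$ for a regular quadrirational YB map.

(ii) If $C=\PP^1$ and $\fs$ is split, the B\"acklund class of $\cH(\fD)$ contains a YB map.
\end{thm}

Several ingredients have a history. Lax pairs were extracted from consistency in \cite{N,BS,SV} when the equations act by projective transformations, and the structure group of a birational YB map was introduced in \cite{E}. The systems $\cH(\fD)$ are built from Hecke modifications of bundles. These are known as B\"acklund transformations \cite{LOZ}, are close to Lax equations on curves \cite{Kr}, and underlie the refactorisation maps of \cite{O}. The main point here is the converse, that there is nothing else. B\"acklund transformations between particular one-field equations were found in \cite{At}. Our genus estimate follows the pattern known for classical $r$-matrices \cite{BD,Ab}, and the alternative used in Proposition \ref{type}(a) is familiar from differential algebraic groups \cite{Ca}.

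The paper is organised as follows. In section \ref{sec2} we attach a finite-dimensional Lie algebra to a consistent system. Section \ref{sec3} extracts the spectral data from it and proves their invariance. In section \ref{sec4} we construct the systems $\cH(\fD)$ and the B\"acklund transformations. Section \ref{sec5} deals with YB maps and with the symmetry method of \cite{PTV}. We end with some open questions.

\section{Consistent systems and their structure algebra}\label{sec2}

\subsection{Systems and B\"acklund transformations}\label{sec:def}

We work over $\CC$. All data are defined over a countable algebraically closed subfield $\Bbbk$, which may be enlarged when convenient. A point is \emph{generic} if it is generic over $\Bbbk$, and \emph{generic over} $z$ if it is generic over $\Bbbk(z)$. An object constructed canonically from a generic point depends rationally on that point. Its dimension or degree is the same at all generic points.

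\begin{defn}\label{system}
Let $V$ (vertices) and $E$ (edges) be irreducible varieties and $A$ an irreducible curve. Let $s,t:E\dashrightarrow V$ and $\alpha:E\dashrightarrow A$ be the source, target and parameter maps. Assume that $(s,\alpha)$ and $(t,\alpha)$ are dominant, with irreducible generic fibres of dimension $d\ge1$. Write $X_{f,\lambda}$ for the fibre of $(s,\alpha)$. Suppose we are given birational maps
\[
\sigma_e(\lambda):X_{t(e),\lambda}\dashrightarrow X_{s(e),\lambda},
\]
depending rationally on $(e,\lambda)$ and called the \emph{transport}. A generic pair of edges $e_1,e_2$ with a common source is completed to a \emph{square} by $e_2'=\sigma_{e_1}^{-1}e_2$ and $e_1'=\sigma_{e_2}^{-1}e_1$. This is a \emph{regular consistent system} if:
\begin{enumerate}
\item[(C1)] $(e_1,e_2)\mapsto(e_1',e_2')$ is a birational map onto the variety of pairs of edges with a common target;
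\item[(C2)] $\sigma_{e_1}(\lambda)\,\sigma_{e_2'}(\lambda)=\sigma_{e_2}(\lambda)\,\sigma_{e_1'}(\lambda)$;
\item[(C3)] $\sigma_e(\lambda)y$ is defined at the generic point of the hypersurface $\lambda=\alpha(e)$, and equals $e$ there;
\item[(C4)] the two ends of a sufficiently long generic path form a generic point of $V\times V$.
\end{enumerate}
\end{defn}

Condition (C2) is three-dimensional consistency and (C3) is regularity. Condition (C4) says that the system is connected. It implies that anything attached to generic vertices and preserved along generic edges is the same for all generic vertices.

\begin{expl}
If $V$ is a point, then $R(e_1,e_2')=(e_1',e_2)$ is a reversible quadrirational YB map, and (C2) is the YB relation. From now on ``YB map'' means this case. If $E=V\times V\times A$, we get the consistent quad equations with $d$ fields which are symmetric in the two lattice directions and birationally solvable for each vertex. Here $\sigma$ sends $f_{1,2}$ to $f_2$, as in (\ref{kdv}). In both cases (C4) is automatic. If $E$ is a subvariety of $V\times V\times A$, we get quad equations with additional relations on the edges. The three-field potential Boussinesq system considered in \cite{PTV} has this form, with $\dim V=3$ and $d=2$.
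\end{expl}

\begin{defn}\label{bt}
Let $\cS$ and $\tilde\cS$ be two systems with the same curve $A$. A \emph{B\"acklund transformation} from $\cS$ to $\tilde\cS$ consists of
\begin{itemize}
\item a variety $Y$, possibly reducible, with a map $q\mapsto(f,\tilde f)$ by which each component dominates $V$ and $\tilde V$;
\item dominant maps $\psi_q(\lambda):X_{f,\lambda}\dashrightarrow\tilde X_{\tilde f,\lambda}$, rational in $(q,\lambda)$;
\item a rational rule which assigns to $q$ and an edge $e$ leaving $f$ a point $q'\in Y$ over $t(e)$ and $t(\tilde e)$, where $\tilde e=\psi_qe$.
\end{itemize}
We require that
\begin{equation}\label{gauge}
\psi_q\,\sigma_e=\tilde\sigma_{\tilde e}\,\psi_{q'},
\end{equation}
that the two ways around a square give the same point of $Y$, and that for generic $(q,e)$ the pairs $(q',e)$ and $(q',\tilde e)$ are generic in the corresponding fibre products. The transformation is \emph{invertible} if the $\psi_q$ are birational. \emph{B\"acklund classes} are the classes of the equivalence relation generated by invertible transformations.
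\end{defn}

So a generic solution of $\cS$ and one initial value of $q$ determine a solution of $\tilde\cS$.

\subsection{The structure algebra}

Choose rational functions on $E$ which are local coordinates on the generic fibre $X_{f,\lambda}$. Derivatives in $f$ are taken with these coordinates fixed. For a generic edge $e$ and $\delta\in T_eE$ put
\[
\xi_e[\delta]=(\delta\sigma_e)\,\sigma_e^{-1}.
\]
This is a rational vector field on $X_{s(e),\lambda}$ which depends rationally on $\lambda$. We call $\delta$ \emph{admissible} if $dt\,\delta=0$.

By (C1) we can vary a generic square so that $e_1'$ is fixed and $e_2'$ moves along a given admissible vector $\delta$. Let $\delta_1,\delta_2$ be the variations of $e_1,e_2$. Differentiating (C2) gives the basic identity
\begin{equation}\label{basic}
\sigma_{e_1*}\,\xi_{e_2'}[\delta]=\xi_{e_2}[\delta_2]-\xi_{e_1}[\delta_1],\qquad
dt\,\delta_2=0,\quad dt\,\delta_1=ds\,\delta,\quad ds\,\delta_1=ds\,\delta_2 .
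\end{equation}
The map $\delta\mapsto\delta_2$ is a bijection of admissible vectors, because $(e_2,e_1')$ are also coordinates on the variety of squares.

\begin{lem}\label{finite}
For generic $(f,\lambda)$, the fields $\xi_e[\delta](\lambda)$, with $e$ a generic edge leaving $f$ and $\delta$ admissible, span a finite-dimensional space.
\end{lem}

\begin{proof}
Fix $\lambda$. Let $E_\lambda$ be the variety of edges with parameter $\lambda$, taken with smooth projective fibres over an open part of $V$. Let $Z$ be the polar divisor of $\xi$ in the variety of pairs $(e,z)\in E\times E_\lambda$ with a common source. It is enough to show that no component of $Z$ dominates both $E$ and $E_\lambda$. For then the poles of $\xi_e[\delta]$ on $X_{f,\lambda}$ lie in a divisor independent of $e$ and have bounded order.

Suppose that $(e_2',y)$ is a generic point of such a component. Let $e_1$ be an edge ending at $s(e_2')$, generic over $(e_2',y,\lambda)$. The pair $(e_1,y)$ is generic. So $\sigma_{e_1}(\lambda)$ is a local isomorphism at $y$, and all $\xi_{e_1}[\delta_1]$ are regular at $\sigma_{e_1}(\lambda)y$. By (\ref{basic}),
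\[
(\sigma_{e_1}e_2',\ \sigma_{e_1}(\lambda)y)\in Z .
\]
Now specialise $\alpha(e_1)$ to $\lambda$. The path $(e_1,e_2')$ is still generic over $\Bbbk$, so $e_2=\sigma_{e_1}e_2'$ is defined. By (C3) the second entry is defined and equals $e_1$. Since $Z$ is closed, $(e_2,e_1)\in Z$. But $(e_2,e_1)$ is a generic pair over $\Bbbk(\lambda)$, a contradiction.
\end{proof}

For generic $f$, let $\fL_f$ be the space of all finite sums
\[
w=\sum_i\xi_{e^i}[\delta^i],\qquad s(e^i)=f,\quad dt\,\delta^i=0,\quad \sum_i ds\,\delta^i=0,
\]
in which each $e^i$ is generic over $f$. We say that $w$ is \emph{free of} $z$ if each $e^i$ is generic over $(f,z)$. The values at $\lambda$ of the elements free of $\lambda$ form a finite-dimensional space $\fg_{f,\lambda}$ of vector fields on $X_{f,\lambda}$. A rational family of vectors has the same span on every Zariski dense set of parameters. So in computing values or jets we may take the elements to be free of any further data.

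Consider objects $U_f$ on which the transport acts, such as spaces of vector fields or of their jets in $\lambda$, subvarieties, or maps defined on $X_{f,\lambda}$. Let them depend algebraically on $f$ and on fixed data $z$. We call $U_f$ \emph{covariant} if $\sigma_e$ carries $U_{t(e)}$ to $U_{s(e)}$ for $e$ generic over $z$.

\begin{lem}\label{cov}
(a) Let $e$ be a generic edge. If $w\in\fL_{t(e)}$ is free of $(e,z)$, then $\sigma_{e*}w\in\fL_{s(e)}$. It is free of $z$ if $e$ is generic over $(s(e),z)$.

(b) A covariant $U_f$ is infinitesimally invariant under every $w\in\fL_f$ free of $z$.

(c) Let $\lambda$ be generic over $f$. Take finitely many generic points of $A$ which are algebraic over $\Bbbk(\lambda)$. The jets of a given order at these points of the elements of $\fL_f$ free of $\lambda$ form a covariant Lie algebra. In particular $\fg_{f,\lambda}$ is a covariant Lie algebra.
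\end{lem}

\begin{proof}
(a) Apply (\ref{basic}) with $e_1=e$ to each term of $w$, and add. The sum of the vectors $\delta_1$ is admissible, since its image under $dt$ is $\sum ds\,\delta^i=0$. The contributions of $\delta_1$ and $\delta_2$ to $ds$ cancel.

(b) Differentiate $\sigma_eU_{t(e)}=U_{s(e)}$ along an admissible $\delta$. The action of $\xi_e[\delta]$ on $U_f$ equals the derivative of $U_f$ along $ds\,\delta$. These derivatives cancel in the sum defining $w$.

(c) By (a) and equality of dimensions the space of jets is covariant. By (b) it is closed under the bracket.
\end{proof}

We call $\fg_{f,\lambda}$ the \emph{structure algebra} and denote its radical by $\fr_{f,\lambda}$.

\begin{lem}\label{trans}
The algebra $\fg_{f,\lambda}$ is transitive at the generic point of $X_{f,\lambda}$.
\end{lem}

\begin{proof}
Let $\mathcal D$ be the distribution on $E_\lambda$ spanned by the vectors $(ds\,\delta,\xi_e[\delta])$ with $\delta$ admissible. Its vertical part is spanned by $\fg_{f,\lambda}$. Take a local section $f\mapsto e(f)$ of $t$ on which $s$ is locally invertible. It defines a local automorphism $\Phi:z\mapsto\sigma_{e(s(z))}z$ of $E_\lambda$. The variation of $e(f)$ along $ds\,\delta$ differs from the vector $\delta_1$ in (\ref{basic}) by an admissible vector. Hence $\Phi$ preserves $\mathcal D$. As the section varies, the fields $(\delta\Phi)\Phi^{-1}$ span $\mathcal D$. So $\mathcal D$ is integrable.

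Let $e_0$ be a generic edge with parameter $\lambda$, and let $y$ run over a small open set of $X_{t(e_0),\lambda}$ around a generic point. For $e$ near $e_0$ with $t(e)=t(e_0)$, the map $e\mapsto\sigma_e(\lambda)y$ is tangent to $\mathcal D$. By (C3) it is holomorphic and sends $e_0$ to $e_0$. So all the points $\sigma_e(\lambda)y$ lie on the leaf through $e_0$. Fixing a generic $e$ and varying $y$, we see that this leaf contains an open part of a generic fibre.
\end{proof}

\section{The spectral data}\label{sec3}

\subsection{The singularity of the transport}

We recall some facts on affine Grassmannians, see \cite{Z}. Let $\fs$ be a simple Lie algebra with adjoint group $S$, and let $O=\CC[[\tau]]$. Every $\CC((\tau))$-linear automorphism of $\fs((\tau))$ has the form $u_1\tau^\mu u_2$. Here $u_1\in S(O)$, $u_2$ is an automorphism of $\fs(O)$, and $\mu$ is a unique dominant coweight, the \emph{type}. If $\fs=\bigoplus\fs^{(j)}$ is the grading by $\mu$, the automorphism sends $\fs(O)$ to the lattice
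\[
\Lambda=u_1\bigoplus_j\tau^j\fs^{(j)}(O).
\]
These lattices form an $S(O)$-orbit $\Gr^\mu$ of dimension $\langle2\rho,\mu\rangle$. The reduction of $\Lambda\cap\fs(O)$ modulo $\tau$ is the parabolic subalgebra $\fp(\Lambda)=u_1(0)\bigoplus_{j\le0}\fs^{(j)}$, which is proper if $\mu\ne0$. The map $\fp$ makes $\Gr^\mu$ an affine bundle over a flag variety, so $\Gr^\mu$ is simply connected.

The pairs $a=(\lambda,\fs_a)$, where $\fs_a$ is a simple ideal of $\fg_{f,\lambda}/\fr_{f,\lambda}$, form a curve covering $A$. The transport identifies the curves at the two ends of an edge $e$. Let $a$ lie over a point which is generic over each end of $e$, and let $\tau$ be a local parameter there. Near $a$ the algebras $\fs_a$ form a trivial bundle, with lattice of regular sections $\fs_a(O)$. We obtain lattices at the source and at the target,
\[
\Lambda_{e,a}=\sigma_{e*}\,\fs_a(O),\qquad \Lambda^*_{e,a}=\sigma_{e*}^{-1}\,\fs_a(O).
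\]
In a generic square, $\sigma_{e_1}$ and $\sigma_{e_1'}$ are regular at every generic point of $A$ which is algebraic over $\Bbbk(\alpha(e_2))$. Over such a point (C2) gives
\begin{equation}\label{lat}
\Lambda_{e_2,a}=\sigma_{e_1*}\Lambda_{e_2',a},\qquad \Lambda^*_{e_2,a}=\sigma_{e_1'*}\Lambda^*_{e_2',a}.
\end{equation}
For $a$ over $\alpha(e)$, let $\mu_a$ be the type of $\Lambda_{e,a}$. We call $a$ \emph{active} if $\mu_a\ne0$. The active points fill a union of components, which we denote by $B_f$. Both $B_f$ and $\mu$ are covariant by (\ref{lat}).

\begin{prop}\label{type}
Let $\alpha$ be generic over $f$, and let $a$ run over the active points above $\alpha$.

(a) For every $m$, the jets of the elements of $\fL_f$ free of $\alpha$ fill $\bigoplus_a\fs_a(O/\tau^m)$.

(b) The map $e\mapsto(\Lambda_{e,a})$ from $X_{f,\alpha}$ to $\prod_a\Gr^{\mu_a}$ is dominant. It is birational if the dimensions agree. Likewise the lattices $(\Lambda^*_{e,a})$ of the edges entering $f$ with parameter $\alpha$ are dense in $\prod_a\Gr^{-\mu_a}$.

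(c) The generic fibres of $e\mapsto(\fp(\Lambda_{e,a}))$ are locally the orbits of $\fr_{f,\alpha}$.
\end{prop}

\begin{proof}
(a) The jets form a Lie algebra $J_m$ which maps onto $\bigoplus\fs_a$. The projection of $J_2$ to $\fs_a(O/\tau^2)$ either contains $\tau\fs_a$ or meets it trivially. In the second case it assigns a $1$-jet to each vector of $\fs_a$. This is a connection on the bundle of algebras $\fs_a$, regular at generic points. It is covariant, so $\sigma_{e*}$ is horizontal. Then $\sigma_{e*}$ is regular and invertible at $a$, and $\mu_a=0$, which is excluded.

So $J_2$ contains elements whose $a$-component is any element of $\tau\fs_a$. Bracket them twice with elements whose reduction modulo $\tau$ lies in $\fs_a$. This removes the other components, so $\tau\fs_a\subset J_2$. Further brackets give $\tau^j\fs_a$ modulo $\tau^{j+1}$ for all $j$.

(b) By (\ref{lat}) the closures of both images are covariant. By Lemma \ref{cov}(b) and part (a) they are invariant under $\prod S_a(O)$, so they are the whole orbits. If the first map is generically finite, the branch locus of the normalisation of $\prod\Gr^{\mu_a}$ in $X_{f,\alpha}$ is covariant too. It is therefore empty, and the degree is one since the orbit is simply connected.

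(c) The map is covariant, hence $\fg_{f,\alpha}$-equivariant, and the radical acts trivially on its target. So the orbits of the radical lie in the fibres.

Conversely, by Lemma \ref{trans} a vector tangent to the fibre at $e$ has the form $c(e)$, where the class of $c\in\fg_{f,\alpha}$ lies in $\fp(\Lambda_{e,a})$ for every $a$ above $\alpha$. For inactive $a$ this is no condition. So $c$ is the value at $\tau=0$ of a regular series $w$ with $w\equiv\sigma_{e*}w'$ modulo $\fr((\tau))$, where $w'$ is regular. Evaluate this congruence at the point $\sigma_e(\lambda)y$, with $y$ generic, and let $\lambda\to\alpha$. By (C3) the point tends to $e$. The value of $\sigma_{e*}w'$ there is $O(\tau)$, because the derivative of $\sigma_e(\lambda)y$ in $y$ is $O(\tau)$. The distribution spanned by the radical is a subbundle near the generic point $e$. So it contains $c(e)$.
\end{proof}

We shall also need the poles of $\xi_e[\delta]$ in $\lambda$, for admissible $\delta$. This field can be completed to an element of $\fL_f$ by terms whose edges are generic over $e$. So its polar part at a point algebraic over $\Bbbk(e)$ and generic over $f$ has well-defined components in the algebras $\fs_b$. If $\Lambda_{e,b}=\fs_b(O)$ for generic $e$, then $\sigma_{e*}$ is holomorphic and invertible in all variables near this point, and the $b$-component has no pole. At an active point $a$ above $\alpha(e)$ the $a$-component does have a pole for some $\delta$. Otherwise $\Lambda^*_{e,a}$ would be constant on the edges with given target and parameter, contrary to Proposition \ref{type}(b).

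\subsection{The spectral curve}

For $w,w'\in\fL_f$ the Killing forms of the algebras $\fs_a$ define a rational function $\kappa(w,w')$ on $B_f$. By Proposition \ref{type}(a), on each component some of these functions are non-constant. Let $C_f$ be the smooth projective curve whose ring of rational functions is the total ring of fractions of the algebra they generate. Let $\pi:B_f\dashrightarrow C_f$ be the natural map. For $a,b$ generic over $f$, we have $\pi(a)=\pi(b)$ if and only if all $\kappa(w,w')$, with $w,w'$ free of $(a,b)$, agree at $a$ and $b$.

By Lemma \ref{cov}(a) the transport preserves $\pi$. By (C4) the pair $(B_f,\pi)$ is independent of $f$ up to isomorphism over $A$. In particular, if $\pi(a)=\pi(b)$, then the points of $A$ below $a$ and $b$ are algebraic over each other. By Lemma \ref{cov}(c) the image of $\fL_f$ in $\fs_a\oplus\fs_b$ is then a subalgebra. It maps onto both summands and is proper, so it is the graph of an isomorphism $\iota_{ab}$.

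Thus the algebras $\fs_a$ descend to a Lie algebra $\fs_f$ over the rational functions on $C_f$. The elements of $\fL_f$ give sections of it, and the transport is defined over $C_f$. By Proposition \ref{type}(a), distinct active points above the same $\alpha$ have distinct images under $\pi$. So $B_f$ is birational to a curve in $A\times C_f$, and
\[
\fD(\cS)=(C_f,\fs_f,B_f,\mu)
\]
are spectral data. By (C4) their isomorphism class does not depend on $f$. Proposition \ref{type}(b) gives $d(\fD(\cS))\le d$.

\begin{lem}\label{moving}
Let $e$ be a generic edge with source $f$ and parameter $\alpha$.

(a) Every pole of $\xi_e$ in $\lambda$ which is generic over $f$ is algebraic over $\Bbbk(\alpha)$.

(b) Let $b\in B_f$ lie over a generic point $\beta$ algebraic over $\Bbbk(\alpha)$. Then $\Lambda_{e,b}\ne\fs_b(O)$ if and only if $\pi(b)=\pi(a)$ for an active $a$ above $\alpha$. In that case $\Lambda_{e,b}=\iota_{ab}\Lambda_{e,a}$.

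Hence the $\fs_f$-component of $\xi_e[\delta]$, for admissible $\delta$, has no pole at the points of $C_f\setminus D(\alpha)$ which are generic over $f$.
\end{lem}

\begin{proof}
(a) Let $\Pi(e)$ be the finite set of such poles, for all admissible $\delta$. In a generic square, a point of $\Pi(e_2')$ is generic over $e_1$. So $\sigma_{e_1}$ and $\xi_{e_1}$ are regular there, and by (\ref{basic}) the point belongs to $\Pi(e_2)$. The two sets have the same size and are therefore equal. Thus $\Pi$ is a covariant function on $X_{f,\alpha}$. It is constant there by Lemmas \ref{cov}(b) and \ref{trans}, and independent of $f$ by (C4).

(b) The ``if'' part and the formula hold because the transport is defined over $C_f$. Suppose that $\Lambda_{e,b}\ne\fs_b(O)$, and consider the image of $\fL_f$ in $\fg_{f,\alpha}\oplus\fs_b$. It is a subalgebra which maps onto both summands, so its intersection with $\fs_b$ is an ideal.

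By (\ref{lat}) the map $e\mapsto\fp(\Lambda_{e,b})$ on $X_{f,\alpha}$ is covariant. So if $w(\alpha)=0$, then $w(b)$ normalises the proper parabolic subalgebra $\fp(\Lambda_{e,b})$ and lies in it. The ideal is therefore zero, and $w(\alpha)\mapsto w(b)$ is a homomorphism of $\fg_{f,\alpha}$ onto $\fs_b$. It factors through an isomorphism $\iota:\fs_a\to\fs_b$ for some $a$ above $\alpha$.

This isomorphism is covariant and continues along the branch $\alpha\mapsto\beta(\alpha)$. Hence it intertwines $\sigma_{e*}$ near $a$ with $\sigma_{e*}$ near $b$. So $\Lambda_{e,b}=\iota\Lambda_{e,a}$ and $a$ is active. The functions $\kappa(w,w')$ agree at $a$ and $b$, so $\pi(a)=\pi(b)$.
\end{proof}

\subsection{Invariance of the spectral data}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Fix generic $(f,\lambda)$ and regard $\xi_e[\delta](\lambda)$ as a function of $e$ and of the admissible vector $\delta$. Let $\fn_{f,\lambda}$ be the smallest space of vector fields modulo which this function is regular along the hypersurface $\alpha(e)=\lambda$. Modulo $\fg_{f,\lambda}$ the function is linear in $ds\,\delta$, so $\fn_{f,\lambda}\subset\fg_{f,\lambda}$. By (\ref{basic}) the space $\fn_{f,\lambda}$ is covariant, so it is an ideal. By the discussion after Proposition \ref{type}, its image in $\fg_{f,\lambda}/\fr_{f,\lambda}$ is the sum of the active ideals. This sum is therefore the quotient of $\fn_{f,\lambda}$ by its radical.

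Now take an invertible B\"acklund transformation, and vary $(q,e)$ with $q'$ fixed. By Definition \ref{bt}, every admissible variation $\delta$ of $e$ and every admissible variation $\tilde\delta$ of $\tilde e$ arises in this way. Differentiating (\ref{gauge}) gives
\[
\tilde\xi_{\tilde e}[\tilde\delta]=\psi_{q*}\,\xi_e[\delta]+(\delta\psi_q)\,\psi_q^{-1}.
\]
The last term is linear in the variation of $q$, with coefficients independent of $e$. It is regular along $\alpha(e)=\lambda$ when $\lambda$ is generic over $q$. So $\psi_q(\lambda)$ maps $\fn$ onto $\tilde\fn$. It therefore identifies the curves $B$ and the algebras $\fs_a$ of the two systems. By (\ref{gauge}) it also identifies the lattices $\Lambda_{e,b}$.

These lattices determine the remaining data. The coweights are their types. Let $a$ be above $\alpha(e)$. By Lemma \ref{moving}(b) and Proposition \ref{type}(b), we have $\pi(b)=\pi(a)$ if and only if $\Lambda_{e,b}$ is non-trivial and is a function of $\Lambda_{e,a}$ as $e$ runs over $X_{f,\alpha}$. Finally, $\iota_{ab}$ is the only isomorphism taking $\fp(\Lambda_{e,a})$ to $\fp(\Lambda_{e,b})$ for all such $e$. Indeed, an automorphism of a simple Lie algebra which fixes every member of a conjugacy class of proper parabolic subalgebras is trivial.
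\end{proof}

\section{Hecke systems and the classification}\label{sec4}

\subsection{A system with prescribed spectral data}\label{sec:hecke}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
\emph{Vertices.} Extend the adjoint group of $\fs$ to a smooth affine group scheme over $C$. Its torsors form a smooth algebraic stack, locally of finite type \cite[Proposition 1]{He}. They are trivial over the generic points of $C$ by Steinberg's theorem \cite{St}.

On each component of $C$ fix a point $p_0$ where the group is reductive, and an Iwahori subgroup $I$ at this point. Let $I_r$ be the $r$-th term of its standard congruence filtration. It is normal in the normaliser of $I$. We consider torsors $P$ with an $I_r$-level structure. Let $\cA_P$ be the sheaf of infinitesimal automorphisms of $P$, so that the tangent space at $P$ is $H^1(\cA_P)$. Fix a component of the stack. For large $r$ its generic point has no automorphisms, and it contains a dense open variety $V$.

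\emph{Edges.} An edge leaving $P$ is a point $\alpha\in A$ together with a lattice $\Lambda_p\in\Gr^{\mu_p}$, relative to $\cA_P$, for each $p\in D(\alpha)$. It defines a Hecke modification of $P$, that is, a new torsor identified with $P$ outside $D(\alpha)$.

The new torsor may lie in another component of the stack. Moving the points of $D(\alpha)$ to $p_0$ shows that a modification at $p_0$ produces the same change of component. The components of the affine flag variety at $p_0$ are represented by elements of the normaliser of $I$, see \cite{Z}, and this normaliser acts on the torsors with level structure. So a fixed element of it brings the modified torsor back to the chosen component. The result is the target $t(e)$. The transport $\sigma_e(\lambda)$ is induced by the identification of $t(e)$ with $P$ near $D(\lambda)$.

The edges entering a given torsor are parametrised by the inverse modifications, of types $-\mu_p$. Modifications at disjoint sets of points commute. This gives the conditions on $s$ and $t$, as well as (C1) and (C2). Two edges with the same ends and parameter differ by an automorphism of $P$ with bounded poles on $D(\alpha)$ which lies in $I_r$ at $p_0$. For large $r$ it is trivial. So $E$ is birational to a subvariety of $V\times V\times A$.

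\emph{Regularity.} Near a point of $D(\alpha)$ trivialise the two torsors so that their identification is $\tau^\mu$. Let $\tau=\varepsilon$ be the nearby point of $D(\lambda)$, and put $O_\varepsilon=\CC[[\tau-\varepsilon]]$. Let $u(\tau)$ be holomorphic with values in the unipotent group with Lie algebra $\bigoplus_{j>0}\fs^{(j)}$. The lattices $u\,(\tau-\varepsilon)^\mu\fs(O_\varepsilon)$ fill an open part of $\Gr^\mu$. The transport sends them to
\[
(\tau^\mu u\,\tau^{-\mu})\,(\tau-\varepsilon)^\mu\,\fs(O_\varepsilon).
\]
The first factor is holomorphic at $\tau=0$. So this expression is holomorphic at $\varepsilon=0$, where it equals $\tau^\mu u\,\fs(O)=\tau^\mu\fs(O)$. This is (C3).

\emph{Connectedness and spectral data.} An admissible variation of $e$ is a deformation of $P$ together with a trivialisation outside $D(\alpha)$. When $\alpha$ is fixed, it is given by an arbitrary polar part in $\bigoplus_p(\Lambda_p+\cA_{P,p})/\cA_{P,p}$, and $ds\,\delta$ is the class of this polar part in $H^1(\cA_P)$. As the lattices vary, these polar parts span a space which is invariant under $\bigoplus_p\cA_{P,p}$ and non-zero at each $p$. So it contains all simple poles at $D(\alpha)$.

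Simple poles at sufficiently many sets $D(\alpha_i)$ generate $H^1(\cA_P)$. Hence the start of a long generic path moves in all directions when its end is fixed. This is (C4).

The same description shows that the elements of $\fL_P$ are rational sections of $\cA_P$, acting on $X_{P,\lambda}$ through their jets at $D(\lambda)$. Since $H^0(\cA_P)=0$, they include all sections with simple poles at $\bigcup_iD(\alpha_i)$, for any generic $\alpha_i$. Such sections have arbitrary jets at any other finite set of generic points. So $\fg_{P,\lambda}$ is the image of $\bigoplus_{p\in D(\lambda)}\fs_p(O)$, and its quotient by the radical is $\bigoplus_p\fs_p$. The functions $\kappa(w,w')$ are defined on $C$ and separate its generic points. The types are the $\mu_p$ by construction. So the spectral data are $\fD$.
\end{proof}

\subsection{A vector bundle on the spectral curve}

We return to an arbitrary system with non-empty spectral data. For $p\in C_f$, let $\cA_{f,p}\subset\fs_f$ be the span, over the local ring of $p$, of the elements of $\fL_f$ free of $p$. If $p$ is generic over $f$, this is the lattice of regular sections. All elements of $\fL_f$ are linear combinations of members of one algebraic family. So among the points algebraic over $\Bbbk(f)$ they have poles at finitely many only, and of bounded order. Hence the lattices $\cA_{f,p}$ define a vector bundle $\cA_f$ on $C_f$.

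\begin{lem}\label{bundle}
For a generic edge $e$ from $f$ to $f'$ with parameter $\alpha$, the map $\sigma_{e*}$ is an isomorphism of $\cA_{f'}$ onto $\cA_f$ outside $D(\alpha)$. At the point $\pi(a)\in D(\alpha)$ the image is $\Lambda_{e,a}$. Moreover, $\cA_f$ is a sheaf of Lie algebras.
\end{lem}

\begin{proof}
The statement about $D(\alpha)$ is the definition of $\Lambda_{e,a}$. Let $p\notin D(\alpha)$. The lattice $\cA_{f',p}$ is spanned by elements $w$ free of $(e,p)$. By the proof of Lemma \ref{cov}(a), $\sigma_{e*}w$ is an element of $\fL_f$ built from $e$ and from edges generic over $(f,p)$. If $p$ is algebraic over $\Bbbk(f)$, this element is free of $p$. Otherwise it is regular at $p$ by Lemma \ref{moving}. In both cases $\sigma_{e*}\cA_{f',p}\subset\cA_{f,p}$.

The lattice $\Lambda_{e,a}$ has the same determinant as $\fs_a(O)$, and $\deg\cA_{f'}=\deg\cA_f$. So all these inclusions are equalities.

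For the last claim, enlarge $\Bbbk$ so that $(B,\pi)$ is defined over it, and identify $C_f$ with $C$ locally in $f$. If $p$ is defined over $\Bbbk$, then $\cA_{f,p}$ is covariant. By Lemma \ref{cov}(b) it is closed under the bracket. If $p$ is not defined over $\Bbbk$, use (C4) to join $f$ by a generic path to a vertex over which $p$ is generic. The transport identifies $\cA_{f,p}$ with a lattice of regular sections, which is a Lie algebra.
\end{proof}

\subsection{The B\"acklund transformation}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
If $\fD$ is empty, the radical is transitive by Proposition \ref{type}(c). Otherwise let $\tilde\cS=\cH(\fD)$, and let $\tilde\cA_P$ be its bundles from Lemma \ref{bundle}.

Consider triples $q=(f,P,\psi)$, where $\psi:\fs_f\to\fs_P$ is an isomorphism of spectral data. We require that $\psi\cA_f\subset\tilde\cA_P(\Delta)$ for some effective divisor $\Delta$ of degree at most $m$. There are only finitely many possibilities for the underlying isomorphism of curves, because $B$ is finite over $A$. So over suitable open parts of $V$ and $\tilde V$ these triples form a variety $Y_m$ of finite type. Choose $m$ so large that some component dominates both $V$ and $\tilde V$.

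Let $q$ lie over generic $f$ and generic $P$, and let $e$ be an edge leaving $f$ and generic over $q$. Define $\tilde e=\psi_qe$ to be the edge leaving $P$ with the same parameter and with lattices $\psi\Lambda_{e,a}$. By Proposition \ref{type}(b) the map $\psi_q$ is dominant, so $\tilde e$ is generic. Put
\[
q'=\bigl(t(e),\ t(\tilde e),\ \psi'\bigr),\qquad \psi'=\tilde\sigma_{\tilde e*}^{-1}\,\psi\,\sigma_{e*}.
\]
At the points of $D(\alpha(e))$ the map $\psi'$ is an isomorphism of lattices, by the choice of $\tilde e$. At all other points it has the same poles as $\psi$, by Lemma \ref{bundle}. Thus $q'\in Y_m$. Relation (\ref{gauge}) follows from (\ref{lat}). The two ways around a square agree by (C2) for the two systems.

The pair $(q',e)$ determines $q$. Indeed, $\tilde e$ is the edge entering $t(\tilde e)$ whose inverse modification is given by the lattices $\psi'\Lambda^*_{e,a}$, and then $P$ and $\psi$ are known. The fibres of $s$ and $t$ have the same dimension. So the locus of $q'$ has dimension at least that of the locus of $q$, and it again dominates $V$ and $\tilde V$.

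Consider the components of $Y_m$ which dominate $V$ and $\tilde V$ and have maximal dimension among such components. By the last paragraph the rule $q\mapsto q'$ maps this finite set to itself. Let $Y$ be the union of the components in one cycle. For generic $q\in Y$ and $e$, the pair $(q',e)$ is generic by the count of dimensions. The pair $(q',\tilde e)$ is then generic by the last statement of Proposition \ref{type}(b). So $Y$ defines a B\"acklund transformation.

If $d=d(\fD)$, then $\psi_q$ is birational by Proposition \ref{type}(b). In general its fibres lie in the orbits of $\fr_{f,\lambda}$ by Proposition \ref{type}(c).
\end{proof}

The solvable part is linear in the following sense. The orbits of one term of the derived series of $\fr_{f,\lambda}$, taken locally modulo the orbits of the next term, carry a transitive commutative algebra. Hence they carry a flat affine structure, and the transport preserves it. So in suitable local coordinates the transport is affine on each of these blocks of variables.

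\begin{expl}
For $d=1$ the only non-empty data have $\fs=\mathfrak{sl}_2$, $\mu=\omega$ and a single point $D(\alpha)$. The B\"acklund class is then determined by the map $A\to C$. For $d=2$ a semisimple system has one of three types: one point with a form of $\mathfrak{sl}_3$ and a fundamental coweight, one point with $(\mathfrak{sl}_2,2\omega)$, or two points with $(\mathfrak{sl}_2,\omega)$. In particular, all systems with $d=2$, split $\mathfrak{sl}_3$, the same fundamental coweight and the same map $A\to C$ are B\"acklund equivalent. This holds whatever their number of vertex fields.
\end{expl}

\section{Yang-Baxter maps and symmetries}\label{sec5}

\subsection{The genus of the spectral curve}

\begin{proof}[Proof of Theorem \ref{yb}]
(i) Fix $\alpha$ generic over $f$. Consider the polar parts at $D(\alpha)$ of the fields $\xi_e[\delta]$, for generic $e\in X_{f,\alpha}$ and admissible $\delta$. By (\ref{basic}) their span is covariant. By Proposition \ref{type}(a) it is a module over $\bigoplus_a\fs_a(O)$. It is finite-dimensional and non-zero at each $a$. So it equals $\bigoplus_a\tau^{-r_a}\fs_a(O)/\fs_a(O)$ with all $r_a\ge1$.

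Take many independent generic parameters $\alpha_i$. Let $\Delta$ be the sum of the divisors $\sum_ar_a\pi(a)$ for all the $\alpha_i$. Then $H^1(\cA_f(\Delta))=0$. Every polar part bounded by $\Delta$ is attained by a sum of fields $\xi_e[\delta]$ whose edges have these parameters. The sum belongs to $\fL_f$ if it satisfies the $v=\dim V$ linear conditions $\sum ds\,\delta=0$. In that case it gives a section of $\cA_f(\Delta)$, by Lemma \ref{moving} and the definition of $\cA_f$. So the polar parts of global sections have codimension at most $v$, that is,
\[
\dim H^1(\cA_f)\le v .
\]
Since $\cA_f$ is a sheaf of Lie algebras, the Killing form embeds it in its dual. So its degree on each component is at most zero. On a component of genus $g$ the Riemann-Roch theorem gives $\dim H^1\ge(g-1)\dim\fs$.

(ii) Repeat the construction of section \ref{sec:hecke} with the constant group $S$ and another level structure, the one used in \cite{HNY}. Take the Iwahori subgroup itself at $p_0=\infty$, and at $0$ a reduction to a maximal unipotent subgroup $U$. The trivial torsor is open in its component. Its automorphism group $S$ acts on the product of the flag variety and $S/U$ with an open orbit and trivial stabiliser. So this component has an open point without automorphisms, and $V$ is a point. The proof of (C1)--(C4) and the computation of the spectral data are unchanged. We obtain a semisimple YB map with data $\fD$. By Theorem \ref{main}(iii) it lies in the class of $\cH(\fD)$.
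\end{proof}

\subsection{The symmetry method}

Let $H$ be an algebraic group acting on $V$ and $E$ and preserving $\alpha$. We call $H$ a \emph{symmetry group} if, for some automorphism $\theta$ of $H$,
\[
s(he)=h\,s(e),\qquad t(he)=\theta(h)\,t(e),\qquad \sigma_{he}\,\theta(h)=h\,\sigma_e .
\]
The automorphism $\theta$ allows for the factors $(-1)^{n_1+n_2}$ which occur in \cite{PTV}. Add $n$ lattice directions with fixed generic parameters $\gamma_1,\dots,\gamma_n$. The solutions on an $n$-cube form the variety $V_n$ of tuples $(f,x_1,\dots,x_n)$ with $x_i\in X_{f,\gamma_i}$.

\begin{prop}
Suppose that $H$ has a dense orbit with trivial stabiliser on $V_n$, so that
\[
n=(\dim H-\dim V)/d .
\]
Then the invariants of $H$ on $(n+1)$-cubes are related by a YB map with $d$ components. The map is defined on $\mathbb Z^{n+2}$, its YB relation on $\mathbb Z^{n+3}$, and it lies in the B\"acklund class of the original system.
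\end{prop}

\begin{proof}
An edge $e$ leaving $f$ sends $q=(f,x_i)$ to $q'=(t(e),\sigma_e^{-1}x_i)$. Fix a generic $q_0\in V_n$ over a vertex $f_0$. A generic $(n+1)$-cube is a pair $(q,e)$ with $q=hq_0$, and its invariant is $\tilde e=h^{-1}e\in X_{f_0,\alpha(e)}$. The edge $\tilde e$ sends $q_0$ to $h_{\tilde e}\,q_0$ for a unique $h_{\tilde e}\in H$. Put $\tilde\sigma_{\tilde e}=\sigma_{\tilde e}\,h_{\tilde e}$ and $\psi_q=h^{-1}$. Then $q'=\theta(h)h_{\tilde e}\,q_0$, which gives (\ref{gauge}). By (C2) the two ways around a square give the same point of $V_n$. So (C1)--(C3) pass to the quotient, which has a single vertex. Finally, $Y=V_n$ is an invertible B\"acklund transformation.
\end{proof}

For the discrete potential KdV equation, the groups of dimensions $1,2,3$ used in \cite{PTV} give $n=0,1,2$. These are the lattice dimensions $2,3,4$ found there. Theorems \ref{main} and \ref{yb} show how far the method can go. If the spectral curve has a component of genus at least two, no symmetry group produces a YB map in this way, in any lattice dimension. If $C=\PP^1$ and $\fs$ is split, a semisimple system is B\"acklund equivalent to a YB map even when it has no symmetries at all.

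\section{Perspectives}

Three questions are not settled here. First, we have not classified the solvable extensions of a given semisimple system. Second, we have not listed the members of a B\"acklund class up to point transformations. Lemma \ref{bundle} suggests that they should be governed by level structures on the spectral curve.

Third, the systems $\cH(\fD)$ in general have relations on the edges, as the potential Boussinesq system does. Which classes contain an equation with $E=V\times V\times A$? For such an equation Theorem \ref{yb} gives $(g-1)\dim\fs\le d$, so genus two requires at least three fields. We do not know whether a regular equation of this kind exists in genus two or higher.

\end{document}
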